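\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\HL}{\mathrm{Ham}^{\mathrm{Lip}}}
\newcommand{\Homeo}{\mathrm{Homeo}_c}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Simplicity of groups of bi-Lipschitz area-preserving homeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the bi-Lipschitz area-preserving homeomorphisms of a closed oriented surface with zero mass flow form a simple group, and that the kernel of the Calabi homomorphism on the bi-Lipschitz area-preserving homeomorphisms of the disc is simple. Thus Banyaga's theorem, which fails for homeomorphisms, holds in the Lipschitz category. The proof bounds commutator length in terms of the Lipschitz constant alone. It follows that all extensions of the Calabi homomorphism to homeomorphisms agree on bi-Lipschitz maps.
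\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Area-preserving maps of low regularity}

Let $(\Sigma,\omega)$ be a closed connected oriented surface with an area form, or the open unit disc $\D$. We are interested in how the algebraic structure of a group of compactly supported area-preserving transformations of $\Sigma$ depends on the regularity of its elements.

The two ends of the scale behave differently. Banyaga \cite{Ba} proved that the group of smooth Hamiltonian diffeomorphisms is simple if $\Sigma$ is closed, and that the kernel of the Calabi homomorphism $\Cal$ is simple if $\Sigma=\D$. For homeomorphisms, the Hamiltonian group is replaced by the kernel of Fathi's mass flow homomorphism. This group is simple in dimension at least three \cite{Fa}, but it is not simple on the disc \cite{CGHS} or on any closed oriented surface \cite{CGHMSS1}. The maps which witness this failure are twists with unbounded derivative.

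Let $\HL(\Sigma,\omega)$ be the group of bi-Lipschitz elements of the kernel of mass flow. On the sphere it consists of all bi-Lipschitz homeomorphisms preserving area and orientation, and on the disc of all compactly supported ones. Ha\"issinsky \cite{Ha} extended $\Cal$ to $\HL(\D,\omega)$, and Humili\`ere \cite{Hu} studied related groups on exact symplectic manifolds.

\begin{que}\label{q}
Does Banyaga's theorem hold for $\HL(\Sigma,\omega)$?
\end{que}

Without the constraint on area, perfectness and simplicity theorems for Lipschitz homeomorphisms are known \cite{AF,Gi}. They rest on conjugating a map into smaller and smaller balls, which is impossible here. Banyaga's proof, and its recent quantitative refinement by Edtmair \cite{Ed}, use an implicit function theorem with loss of derivatives. There are two further difficulties in the Lipschitz class: smooth maps are not dense in the Lipschitz norm, and a bi-Lipschitz map does not come with a factorization into maps close to the identity in that norm. To our knowledge, Question \ref{q} has not been answered for any surface. We answer it affirmatively.

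\begin{thm}\label{t:simple}
The following groups are simple:
\begin{enumerate}
\item the group $\HL(\Sigma,\omega)$, for every closed connected oriented surface $\Sigma$;
\item the kernel of $\Cal:\HL(\D,\omega)\to\R$.
\end{enumerate}
In particular, $\Cal$ identifies the abelianization of $\HL(\D,\omega)$ with $\R$.
\end{thm}

\subsection{A uniform bound on commutator length}

Theorem \ref{t:simple} is deduced from a local statement. Write $B_r\subset\R^2$ for the open disc of radius $r$ about the origin.

\begin{thm}\label{t:local}
For every $L$ there is $N$ with the following property. Every $L$-bi-Lipschitz area-preserving homeomorphism $f$ of $\R^2$, supported in $B_1$ and with $\Cal(f)=0$, is a product of at most $N$ commutators of $N$-bi-Lipschitz area-preserving homeomorphisms supported in $B_N$.
\end{thm}

For smooth $f$ the bound depends on the first derivative only, whereas the bound in \cite{Ed} holds on a $C^\infty$ neighbourhood of the identity. On the other hand, our factors are only bi-Lipschitz.

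\subsection{Extensions of Calabi}

Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS2} proved that the smooth Calabi homomorphism extends, in infinitely many ways, to the group $\Homeo(\D,\omega)$ of compactly supported area-preserving homeomorphisms. Combining their theorem with ours gives the following.

\begin{cor}\label{c:cal}
Let $f\in\HL(\D,\omega)$. Every homomorphism $\Homeo(\D,\omega)\to\R$ extending the smooth Calabi homomorphism takes the value $\Cal(f)$ at $f$. Moreover, $f$ is a product of commutators in $\Homeo(\D,\omega)$ if and only if $\Cal(f)=0$.
\end{cor}

\subsection{Ideas of the proofs and their sources}

Suppose that, at the cost of boundedly many commutators, each map in some uniformly bi-Lipschitz class can be replaced by a map of the same class supported in a disc of half the radius. Then an infinite repetition, in the tradition of Anderson, Mather and Fathi \cite{An,Ma,Fa}, writes every map in the class as a product of commutators. We use this principle twice.

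The first use shows that any bi-Lipschitz map is, modulo commutators, a product of maps of small distortion. David, Romney and Schul \cite{DRS} used the corona decompositions of David and Semmes \cite{DS} to factor a bi-Lipschitz map into maps of small distortion off a set of small measure. We need an area-preserving version which can be iterated on the exceptional set with no growth of the distortion. To get it, we write the map once and for all as an infinite product of smooth local pieces, partially ordered as a heap in the sense of Viennot \cite{Vi}. Every exceptional map is then a sub-product of this one product.

The second use concerns maps of small distortion. We split such a map into many approximate roots and translate them at random, which makes the derivative close to the identity in $L^2$. A Calder\'on--Zygmund decomposition then confines the remaining distortion to discs of small total area.

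In both cases we must move infinitely many discs, of all sizes, into one small disc using boundedly many conjugations. We do this with a spectral gap for rotations of the sphere. Spectral gaps were used to construct matchings on the sphere by Grabowski, M\'ath\'e and Pikhurko \cite{GMP}. The device of reserving a place for a point before its neighbours fill up comes from online matching in expanders \cite{FFP,BZ}.

\subsection{Organization of the paper}

Section \ref{s:prelim} collects preliminaries, and Section \ref{s:compress} treats the problem of moving discs. Section \ref{s:scales} constructs the infinite product, which is used in Section \ref{s:reduce} to reduce to small distortion. Theorem \ref{t:local} is proved in Section \ref{s:small}. Theorem \ref{t:simple} and Corollary \ref{c:cal} are proved in Section \ref{s:simple}.

\section{Preliminaries}\label{s:prelim}

\subsection{The groups and the Calabi homomorphism}

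Discs in the plane are round and open, $tD$ is the concentric dilate of a disc $D$, and $|E|$ is the area of a set $E$. A map is \emph{supported in} $E$ if it is the identity outside $E$. A \emph{translate} or \emph{rescaling} of a map is its conjugate by a translation or dilation.

Let $G$ be the group of compactly supported area-preserving bi-Lipschitz homeomorphisms of $\R^2$, and $G^\infty$ its subgroup of smooth maps. Let $G(U)$ consist of the elements supported in a compact subset of $U$. For $f\in G$ put
\[\|f\|=\operatorname{ess\,sup}|Df-I|,\]
using the operator norm. As $\det Df=1$, the maps $f$ and $f^{-1}$ have the same Lipschitz constant, and $\|f^{-1}\|=\|f\|$. Also $1+\|fg\|\le(1+\|f\|)(1+\|g\|)$.

Suppose that countably many $L$-Lipschitz maps $g_i\in G$ are supported in disjoint open subsets of a bounded set. Their product is a limit of finite products, so it is an $L$-Lipschitz element of $G$, of norm $\sup\|g_i\|$. Conversely, an element of $G$ supported in a disjoint union of Jordan domains preserves each of them and is such a product.

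Let $\lambda_0=\frac12(x\,dy-y\,dx)$. For $f\in G$ we have $f^*\lambda_0-\lambda_0=dS_f$ for a unique compactly supported Lipschitz function $S_f$, and $S_{fg}=S_f\circ g+S_g$. Hence $\Cal(f)=\frac12\int S_f\,\omega$ is a homomorphism. On $G^\infty$ it is the usual Calabi homomorphism. The definition gives
\begin{equation}\label{e:cal}
|\Cal(f)|\le Cr^4\|f\|\quad\text{if $f$ is supported in a disc of radius $r$.}
\end{equation}
Fix a smooth Hamiltonian flow $\tau^t$ supported in $B_2\setminus\overline{B_1}$, with $\Cal(\tau^t)=t$. Its rescaling $\tau_r^t$ by the factor $r$ has Calabi invariant $r^4t$, and $\|\tau^t_r\|\le C|t|$ for $|t|\le1$.

\subsection{Generating functions}

We use generating functions of class $C^{1,1}$, as in \cite{Hu}. Let $J$ be the rotation by $\pi/2$. For a compactly supported $u\in C^{1,1}(\R^2)$ with $|D^2u|\le1$, set
\[p_u^\pm=\id\pm\tfrac12J\nabla u,\qquad \Phi_u=p_u^+\circ(p_u^-)^{-1}.\]
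The maps $p_u^\pm$ are homeomorphisms which change distances by a factor in $[\frac12,\frac32]$. Both have Jacobian $1+\frac14\det D^2u$. So $\Phi_u\in G$, and
\begin{equation}\label{e:gen}
D\Phi_u\circ p_u^-=I+JD^2u\,\bigl(I-\tfrac12JD^2u\bigr)^{-1}.
\end{equation}
In particular $|D\Phi_u\circ p_u^--I|$ lies between $\frac23|D^2u|$ and $2|D^2u|$.

Conversely, let $f\in G$ be supported in a disc $D$, with $\|f\|\le\frac12$. The vector field $(f-\id)\circ(\frac{f+\id}2)^{-1}$ has derivative $2(Df-I)(Df+I)^{-1}$, which is traceless because $\det Df=1$. It therefore equals $J\nabla u$ with $u=0$ outside $D$, and $f=\Phi_u$.

We shall use the following locality property, which is clear from the definition:
\begin{equation}\label{e:loc}
\text{if $v$ vanishes outside an open set $U$, then $\Phi_u^{-1}\Phi_{u+v}$ is supported in $p_u^-(U)$.}
\end{equation}
It will only be applied when $\nabla v$ also vanishes outside $U$.

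\subsection{Bounded equivalence}

\begin{defn}
For $f,g\in G$, write $f\sim_Ng$ if $fg^{-1}$ is a product of at most $N$ commutators of $N$-Lipschitz elements of $G$ supported in $B_N$. If $B_N$ is replaced by $B_{Nr}$, we say that $f\sim_Ng$ \emph{at scale} $r$.
\end{defn}

We write $f\sim g$ when $N$ depends only on the parameters fixed in the statement being proved. For maps with bounded Lipschitz constants and supports, the following operations increase $N$ by a controlled amount: combining two equivalences, permuting boundedly many factors, and conjugating a factor. In particular, a factor may be translated by a bounded vector.

A class of smooth embeddings is \emph{bounded} if their bi-Lipschitz constants, and their derivatives of each positive order, are uniformly bounded. For a subset of $G^\infty$ we also require that the supports lie in a fixed disc.

\begin{lem}\label{l:smooth}
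Let $\mathcal K\subset G^\infty$ be a bounded class of maps supported in $B_r$.
\begin{enumerate}[(a)]
\item There is $N$ such that $s\sim_N\id$ for all $s\in\mathcal K$ with $\Cal(s)=0$.
\item There is $C$ such that, for $0<\varepsilon\le1$, each $s\in\mathcal K$ is a product of at most $C(1+\|s-\id\|_{C^2}/\varepsilon)$ elements of $G$ of norm at most $\varepsilon$, supported in $B_{2r}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The smooth maps supported in $\overline{B_r}$ with $\Cal=0$ form a Polish group in the $C^\infty$ topology. Its subsets $\{s\sim_N\id\}$ are closed, by Arzel\`a--Ascoli, and they cover it, by Banyaga's theorem. By Baire's theorem one of them has interior. Finitely many left translates of that subset cover the relatively compact set $\mathcal K\cap\ker\Cal$.

(b) If $b=\|s-\id\|_{C^2}$ is below a small constant, then $s=\Phi_u$ with $\|u\|_{C^3}\le Cb$. Hence $\|\Phi_{(i+1)u/n}\Phi_{iu/n}^{-1}\|\le Cb/n$ for $0\le i<n$. Any other $s\in\mathcal K$ is the product of such a map and a member of a fixed finite set. Each member of this set is joined to the identity by a smooth area-preserving isotopy in $B_{2r}$, which we subdivide.
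\end{proof}

Here is the infinite repetition mentioned in the introduction. The case $n=0$ is allowed.

\begin{lem}\label{l:swindle}
For $j\ge0$, let $F_j,w_{j,1},\dots,w_{j,n}\in G$ be supported in $B_{2^{-j}}$, with $F_j$ $L$-Lipschitz and $\|w_{j,i}\|\le\varepsilon\le1$. Suppose that
\[F_j\sim_N w_{j,1}\cdots w_{j,n}F_{j+1}\quad\text{at scale }2^{-j}.\]
Then $F_0\sim_{N'}w_1\cdots w_n$, where the $w_i$ are supported in $B_{N'}$, $\|w_i\|\le\varepsilon$, and $N'$ depends only on $L,N,n$.
\end{lem}

\begin{proof}
Put $s_j=N2^{-j}$ and $z_j=(10s_j,0)$. The discs $B(z_j,s_j)$ are disjoint. For uniformly Lipschitz maps $g_j$ supported in $B_{s_j}$, let $\langle g_j\rangle$ be the product of their translates by $z_j$. This operation respects products, so
\[\langle F_j\rangle\sim w_1\cdots w_n\langle F_{j+1}\rangle,\qquad w_i=\langle w_{j,i}\rangle.\]
Choose rescalings of one element of $G^\infty$ which are supported in the rectangles $(3s_j,12s_j)\times(-2s_j,2s_j)$ and translate $B(z_j,2^{-j-1})$ to $B(z_{j+1},2^{-j-1})$. Rectangles whose indices have the same parity are disjoint. So, after one conjugation for each parity, $\langle F_{j+1}\rangle$ becomes $\langle F_j\rangle$ with the factor $j=0$ removed. Cancelling this map gives the result.
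\end{proof}

\subsection{Tools from harmonic analysis}

A bounded open set $\Omega\subset\R^2$ has a family of \emph{Whitney discs} $D_i=B(x_i,r_i)$, with $r_i=\operatorname{dist}(x_i,\partial\Omega)/100$. The discs $\frac12D_i$ cover $\Omega$, and the family splits into $m_0$ subfamilies in each of which the discs $30D_i$ are disjoint. Here $m_0$ is an absolute constant. In particular $\sum|D_i|\le m_0|\Omega|$.

Let $\mathcal M$ be the uncentred Hardy--Littlewood maximal operator. The next lemma is the Calder\'on--Zygmund decomposition of a Sobolev function; compare \cite{Au}.

\begin{lem}\label{l:CZ}
Let $u\in W^{2,2}(\R^2)$ have compact support, let $\lambda>0$, and let $D_i$ be the Whitney discs of $\Omega=\{\mathcal M|D^2u|>\lambda\}$. Then $u=u_\lambda+\sum b_i$, where $|D^2u_\lambda|\le C\lambda$ and $b_i$ has compact support in $D_i$. If $|D^2u|\le\kappa$, then $|D^2b_i|\le C\kappa$. The constant $C$ is absolute.
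\end{lem}

\begin{proof}
Take a partition of unity $\chi_i\in C_c^\infty(D_i)$ on $\Omega$ with $|D^k\chi_i|\le Cr_i^{-k}$ for $k\le2$. Let $P_i$ be the affine function such that $u-P_i$ and its gradient have mean zero on $D_i$, and put $b_i=\chi_i(u-P_i)$. The last assertion is then clear. Since $200D_i$ leaves $\Omega$, the mean of $|D^2u|$ on it is at most $\lambda$. By Poincar\'e's inequality $\|D^2b_i\|_{L^1}\le C\lambda|D_i|$. So $\sum b_i$ converges in $W^{2,1}$, and $|D^2u_\lambda|=|D^2u|\le\lambda$ almost everywhere off $\Omega$. On $\Omega$ we have $u_\lambda=\sum\chi_iP_i$. The bound follows there because $|P_i-P_j|+r_i|\nabla(P_i-P_j)|\le C\lambda r_i^2$ on $D_i$ whenever $D_j$ meets $D_i$.
\end{proof}

Every point of $\Omega$ lies in a disc contained in $\Omega$ which meets the support of $u$. So if $|\Omega|$ is small, then $\Omega$ lies within distance $1$ of that support.

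We also need quantitative differentiation. Let $F:\R^2\to\R^2$ be $1$-Lipschitz, let $D$ be a disc of radius $r$, and let $t>0$. Let $N_1(x)$ be the number of integers $k$ with $2^{-k}\le6r$ such that no affine map is uniformly $t2^{-k}$-close to $F$ on $B(x,2^{-k})$. Let $E_k(x)$ be the mean of $DF$ over the dyadic square of side $2^{-k}$ containing $x$. Let $N_2(x)$ be the supremum of the $p$ for which there are $k_1<k_1'\le k_2<\dots\le k_p<k_p'$ with $2^{-k_1}\le r$ and $|E_{k_i}(x)-E_{k_i'}(x)|>t$ for all $i$.

\begin{lem}\label{l:QD}
We have $\int_D(N_1+N_2)\le C(t)|D|$.
\end{lem}

\begin{proof}
For $N_1$ this is the weak geometric lemma for Lipschitz functions, a standard consequence of Dorronsoro's theorem \cite{Do,DS}. For $N_2$, stop the bounded martingale $E_k$ each time it has moved by at least $t/2$ since the previous stop. Each interval $(k_i,k_i']$ contains a stop. By orthogonality of martingale increments, the mean number of stops on each initial square is at most $C/t^2$.
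\end{proof}

\section{Compressing a family of discs}\label{s:compress}

Call a countable family of discs \emph{sparse} if the discs $10D$ are disjoint. In this section we show that a map supported in a sparse family of small area can be moved into a small disc at bounded cost.

\begin{prop}\label{p:compress}
Let $0<\sigma\le1$. There is $\delta>0$ and, for each $L$, there is $N$, with the following property. Let $\mathcal F_1,\dots,\mathcal F_{m_0}$ be sparse families of discs in $B_{10}$, of total area at most $\delta$. Let $q_j=\prod_{D\in\mathcal F_j}q_{j,D}$, where $q_{j,D}\in G$ is $L$-Lipschitz and supported in $D$. Then $q_1\cdots q_{m_0}\sim_Nq$, where $q$ is a product of translates of all the $q_{j,D}$, and the doubles of the translated discs are disjoint and contained in $B_\sigma$.
\end{prop}

The proof rests on a matching lemma on the round sphere. We write $\mu$ for its normalized area.

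\begin{lem}\label{l:match}
There is an absolute constant $m_1$ with the following property. For every cap $\Delta$ there are $\delta>0$ and a finite set $S$ of rotations such that, given disjoint caps $\Delta_i$ of total measure at most $\delta$, one can choose $\rho_i\in S$ and colour the caps with $m_1$ colours so that $\rho_i\Delta_i\subset2\Delta$ and the caps $\rho_i\Delta_i$ of each colour are disjoint.
\end{lem}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{p:compress}]
Choose $\sigma'$ so that $B_\sigma$ contains $m_0m_1$ disjoint discs of radius $\sigma'$. Let $\iota$ be a smooth area-preserving $1.01$-bi-Lipschitz embedding of $B_{100}$ in a sphere of large radius, and choose $\Delta$ with $2\Delta\subset\iota(B_{\sigma'})$. To $D=B(x,r)\in\mathcal F_j$ associate the cap of radius $9r$ about $\iota(x)$. These caps are disjoint, and Lemma \ref{l:match} gives each of them a rotation $\rho$ and a colour.

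The map $\Theta=\iota^{-1}\rho\,\iota$ is defined on $B_{30}$, preserves area and is $1.03$-bi-Lipschitz. Its restriction to $B_{20}$ extends to an element of $G^\infty$, still denoted $\Theta$. Only a fixed finite set of such maps occurs. For given $j$ and colour, the discs $B(\Theta x,8r)$ are disjoint and lie in $B_{\sigma'}$.

We now correct $\Theta$ to a translation on $D$. The embedding
\[k(z)=r^{-1}\bigl(\Theta^{-1}(\Theta x+rz)-x\bigr),\qquad z\in B_5,\]
is joined to its linear part by the maps $k(sz)/s$, and then to the identity by polar decomposition. All these maps fix $0$, preserve area and are $1.03$-bi-Lipschitz. The Hamiltonian of the isotopy is uniformly bounded in $C^2(B_4)$. Cutting it off outside $B_3$ gives a uniformly Lipschitz element of $G^\infty$, supported in $B_4$ and equal to $k$ on $B_2$. Rescaling, we get a map $a_D$ supported in $B(\Theta x,4r)$ such that $a_D\Theta$ is a translation on $D$.

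Sort the discs into classes according to $j$, the colour and $\rho$. The number of classes is bounded. For each class, the single map $(\prod_Da_D)\Theta$ conjugates every $q_{j,D}$ to its translate supported in $B(\Theta x,r)$. Finally, translate the $m_0m_1$ resulting copies of $B_{\sigma'}$ to disjoint positions in $B_\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:match}]
In this proof $B(x,r)$ is a cap. We use the inequality $\mu(B(x,tr))\le t^2\mu(B(x,r))$ for $t\ge1$.

By Lubotzky, Phillips and Sarnak \cite{LPS}, for every $\nu>0$ there is a finite set $S$ of rotations such that the operator $P\phi(x)=|S|^{-1}\sum_{\rho\in S}\phi(\rho x)$ has $L^2$ norm at most $\nu$ on functions of mean zero. Put $s=\mu(\Delta)/4$. Chebyshev's inequality gives, for every measurable $V$,
\begin{equation}\label{e:exp}
\mu\{P1_V\ge s\}\le s^{-2}\bigl(\nu^2+\mu(V)\bigr)\mu(V).
\end{equation}
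For small $\nu$ we have $P1_\Delta\ge2s$ everywhere. Indeed, let $\Delta'$ be the concentric cap of measure $3s$. The set where $P1_{\Delta'}<2s$ has measure at most $\nu^2/s^2$, so it contains no cap whose radius is the difference of the radii of $\Delta$ and $\Delta'$. We fix $\nu$ and $\delta$ so that, in addition,
\begin{equation}\label{e:small}
144\,s^{-2}(\nu^2+432\delta)\le\tfrac12,
\end{equation}
and so that a cap of measure $\delta$ has less than half the radius of $\Delta$.

\medskip\noindent\textbf{Step 1: the procedure.}
We run through the stages $r=r_0,r_0/2,r_0/4,\dots$, where $r_0$ is the largest radius of a $\Delta_i$. Choose maximal $r$-separated sets $Y_r$ and nearest point maps $\pi_r$ onto them. At stage $r$ we make finitely many \emph{requests} $(x,r)$ and give them distinct \emph{slots} $(y,r)$, with $y\in Y_r$. At any moment, put
\[T=\bigcup_{\text{requests }(x,r')}B(x,r'),\qquad Z=\bigcup_{\text{slots in use }(y,r')}B(y,5r').\]
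Call $x$ \emph{crowded} if $P1_Z(x)\ge s$. Let $Z_r$ be the set $Z$ at the beginning of stage $r$. A slot is \emph{allowed} for $(x,r)$ if it is $(\pi_r(\rho x),r)$ for some $\rho\in S$ with $\rho x\in\Delta\setminus Z_r$.

Stage $r$ goes as follows. As long as some $x\notin T$ is crowded, or is the centre of a $\Delta_i$ with radius in $(r/2,r]$, make the request $(x,r)$. Then reassign distinct allowed slots to the requests of this stage, in such a way that every slot in use stays in use.

The caps $B(x,r'/2)$ of all requests are disjoint. So each stage ends, and when it does, all crowded points lie in $T$. Let $t$ be the total measure of these caps. We show by induction that the reassignment is possible and that $t\le2\delta$. Just after a new request is made, the inductive hypothesis gives $t\le3\delta$.

\medskip\noindent\textbf{Step 2: the reassignment.}
A point $x$ requested at stage $r$ was not crowded when the stage began. So $\rho x\in\Delta\setminus Z_r$ for a proportion at least $s$ of the $\rho\in S$. Suppose that some $n$ requests of this stage have fewer than $n$ allowed slots in total. Let $V$ be the union of the caps $B(y,2r)$ over those slots, and let $v$ be the measure of a cap of radius $r/2$. Then $\mu(V)\le16nv\le48\delta$, and $P1_V\ge s$ on the $n$ caps $B(x,r/2)$. By \eqref{e:exp} and \eqref{e:small} we get $nv\le nv/2$, which is absurd. So Hall's condition holds. An augmenting path extends the previous assignment to the new request and keeps all its slots in use.

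\medskip\noindent\textbf{Step 3: the bound on $t$.}
Requests at centres of the $\Delta_i$ contribute at most $\delta$ to $t$. Let $Z^+$ be the union of the caps $B(y,6r')$ over the slots in use, so that $\mu(Z^+)\le144t\le432\delta$. If $(x,r')$ was requested because $x$ was crowded, then $P1_{Z^+}\ge s$ on $B(x,r'/2)$. This held when the request was made, and $Z^+$ only grows. By \eqref{e:exp} and \eqref{e:small}, such requests contribute at most $t/2$. Hence $t\le2\delta$.

\medskip\noindent\textbf{Step 4: conclusion.}
Colour each $Y_r$ with $m_1$ colours so that points of the same colour are at least $6r$ apart. If slots $(y,r)$ and $(y',r')$ are in use and $r'\ge2r$, then $\operatorname{dist}(y,y')\ge5r'-r\ge3r+3r'$. So the caps $B(y,3r)$ of all slots in use of one colour are disjoint.

The centre of each $\Delta_i$ lies in $B(x,r)$ for a request $(x,r)$ with $r$ at least the radius of $\Delta_i$. Fix, for each request, a rotation $\rho$ which makes its final slot $(y,r)$ allowed. Give $\Delta_i$ this rotation and the colour of $y$. Then $\rho\Delta_i\subset B(\rho x,2r)\subset B(y,3r)\cap2\Delta$. Caps attached to the same request are moved by the same rotation, so they also remain disjoint.
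\end{proof}

\section{Factorization by scales}\label{s:scales}

In this section $f\in G$ is $L$-Lipschitz, and all constants depend only on $L$. Our aim is to write $f$ as an infinite product of smooth maps supported in small discs, and to control its sub-products.

\subsection{Smooth models}

Call an affine map \emph{admissible} if its linear part has determinant $1$ and norm at most $2L$. A smooth diffeomorphism $g$ of the plane is a \emph{model of $f$ at scale $r$} if it is $C$-bi-Lipschitz and, for all $x$, all admissible $A$ and all $m\ge0$,
\begin{equation}\label{e:model}
r^m|D^m(g-A)(x)|\le C_m\sup_{B(x,Rr)}|f-A|.
\end{equation}
Taking $A$ to be a translation, we see that $|g-f|\le Cr$, and that models rescaled to $r=1$ form a bounded class. Taking $A=\id$, we see that $g$ is supported within distance $Rr$ of the support of $f$.

\begin{prop}\label{p:models}
There are constants $C,C_m,R$, an integer $\ell$, and maps $f_n\in G^\infty$, $n\ge0$, such that, with $r_n=2^{-n/\ell}$:
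\begin{enumerate}[(i)]
\item $f_n$ is a model of $f$ at scale $r_n$;
\item there is a finite family of disjoint discs $B$ of radius $Rr_n$ such that $f_n^{-1}f_{n+1}$ is supported in the union of the discs $\frac12B$.
\end{enumerate}
\end{prop}

We glue local approximations taken from a finite list, a method used by Tukia and V\"ais\"al\"a \cite{TV}. We need two facts from the topology of surfaces. First, a topological embedding of a planar open set in $\R^2$ can be approximated by smooth embeddings, with no change near a closed set around which it is already a smooth embedding \cite{Mu}. Second, let $X$ be compact in an open set $O$. Then an embedding $O\to\R^2$ which is sufficiently $C^0$-close to the inclusion agrees near $X$ with a homeomorphism that is compactly supported in $O$ and $C^0$-close to the identity \cite{EK}.

\begin{lem}\label{l:ext}
Let $X$ be compact in a bounded open set $O\subset\R^2$, and let $\varepsilon>0$. There is $\delta>0$ with the following property. Given a bounded class of embeddings $\varphi:O\to\R^2$ with $|\varphi-\id|\le\delta$, one can assign to each $\varphi$ a diffeomorphism $\psi$ supported in $O$, with $\psi=\varphi$ on $X$ and $|\psi-\id|<\varepsilon$. The maps $\psi$ form a bounded class, and $\|\psi-\id\|_{C^m}\le C_m\|\varphi-\id\|_{C^m(O)}$ for $m\ge1$, with constants depending on $X$, $O$, $\varepsilon$ and the given class.
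\end{lem}

\begin{proof}
The closure of the class in $C^\infty_{\rm loc}(O)$ is compact and consists of embeddings. For each $\varphi_0$ in it, the two facts give a diffeomorphism $\psi_0$ with the first three properties. Fix $\chi\in C_c^\infty(O)$ equal to $1$ on $X$. If $\varphi$ is $C^1$-close to $\varphi_0$ on the support of $\chi$, then $\psi_0+\chi\cdot(\varphi-\varphi_0)$ has these properties for $\varphi$. Use this formula with $\varphi_0=\psi_0=\id$ near the identity, and cover the rest of the class by finitely many such neighbourhoods. The last estimate follows from the formula near the identity, and from boundedness elsewhere.
\end{proof}

\begin{lem}\label{l:glue}
There is $\delta=\delta(L)>0$ with the following property. For any bounded class, there is a rule which assigns a diffeomorphism $g$ of $\R^2$ to each family of embeddings $g_v:B(v,5)\to\R^2$, $v\in\Z^2$, that lie in the class and satisfy $|g_v-f|\le\delta$. With constants depending on $L$ and the class:
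\begin{enumerate}[(a)]
\item $g$ is $C$-bi-Lipschitz, and for every affine $A$ and $m\ge1$,
\[\|g-A\|_{C^m(B(x,1))}\le C_m\max_{|v-x|<20}\|g_v-A\|_{C^m(B(v,5))};\]
\item $g(x)$ depends only on the $g_v$ with $|v-x|<20$, and if these are restrictions of one map, then $g(x)$ is the value of that map.
\end{enumerate}
\end{lem}

\begin{proof}
Number the four cosets of $2\Z^2$ and call the numbers colours. Let $Q_v(t)$ be the open square with centre $v$ and side $2t$, and put $t_i=1-i/12$. Let $U_i$ be the union of the squares $Q_v(t_i)$ of colour at most $i$, so that $U_4=\R^2$. We construct embeddings $g^i:U_i\to\R^2$ in a bounded class, with $|g^i-f|\le\delta_i$. Here $\delta=\delta_1\ll\delta_2\ll\delta_3\ll\delta_4=1/(80L)$ are chosen in decreasing order. Put $g^1=g_v$ on each square of colour $1$.

Let $v$ have colour $i+1$. Put $O=U_i\cap B(v,2)$. Let $X\subset O$ be the intersection of $\overline{B(v,3/2)}$ with the union of the squares $\overline{Q_w(t_{i+1})}$ of colour at most $i$. Up to translation, $(X,O)$ depends only on $i$. By a degree argument, the image of $g_v$ contains $B(f(x),1/L)$ for each $x\in O$. So $\varphi=g_v^{-1}g^i$ is defined on $O$, and
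\[|\varphi-\id|\le2L\delta_i,\qquad \|\varphi-\id\|_{C^m(O)}\le C_m\|g^i-g_v\|_{C^m(O)}.\]
Let $\psi$ be given by Lemma \ref{l:ext}, with $\varepsilon=\delta_{i+1}/2L$. Define $g^{i+1}=g_v\psi$ on $Q_v(t_{i+1})$, and $g^{i+1}=g^i$ on the squares $Q_w(t_{i+1})$ of earlier colours. The definitions agree on overlaps, and in fact $g^{i+1}=g_v\psi$ on all of $U_{i+1}\cap Q_v(1)$.

On any two points at distance less than $1/20$, the map $g^{i+1}$ agrees with $g^i$ or with a single $g_v\psi$. For points further apart, closeness to $f$ gives a bi-Lipschitz estimate. Hence $g^{i+1}$ is uniformly bi-Lipschitz, and the same reasoning applies to $g^1$. Put $g=g^4$. Each step preserves the linear estimate in (a), increases the range of dependence by less than $4$, and gives $\psi=\id$ when $\varphi=\id$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:models}]
We first ignore the condition on area, and restore it in Step 3.

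\medskip\noindent\textbf{Step 1: a model at each dyadic scale.}
Rescale so that the scale is $1$, and let $\delta$ be as in Lemma \ref{l:glue}. If some admissible map is $\delta$-close to $f$ on $B(v,5)$, let $g_v$ be a closest one. Otherwise choose a smooth embedding $g_v$ which is $\delta$-close to $f$ and belongs, up to translations of source and target, to a finite list depending only on $L$. Such a list exists because the $L$-bi-Lipschitz embeddings of $\overline{B_6}$ fixing $0$ form a compact set.

For every admissible $A$ we have $\|g_v-A\|_{C^m}\le C_m\sup_{B(v,5)}|f-A|$. In the first case, this is because $g_v-A$ is affine and bounded by twice the supremum. In the second case, the supremum is at least $\delta$. Gluing therefore gives a model. We obtain in this way a model $g_k$ at scale $2^{-k}$ for each $k\ge0$.

\medskip\noindent\textbf{Step 2: passing from $g_k$ to $g_{k+1}$.}
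Both maps are $C2^{-k}$-close to $f$. Take as unit of length a large constant multiple of $2^{-k}$, so that both are $\delta$-close to $f$. For each $v$, choose either $g_k$ or $g_{k+1}$ on $B(v,5)$, and glue. All the results are models at scale $2^{-k}$, with uniform constants. The two constant choices give $g_k$ and $g_{k+1}$. Changing the choice on a set of points $v$ changes the result only within distance $C2^{-k}$ of this set.

\medskip\noindent\textbf{Step 3: a local correction of the area.}
Let $g$ be a model at scale $1$. Let $(\chi_i)$ be a partition of unity with bounded derivatives of all orders and $\chi_i\in C_c^\infty(B(v_i,1))$, where each unit disc contains boundedly many $v_i$. The bounded one-form
\[\alpha=\tfrac12\,\omega(g-f,\,dg+df)\]
satisfies $d\alpha=g^*\omega-f^*\omega=g^*\omega-\omega$. Let $\gamma_i$ be the primitive of $g^*\omega-\omega$ given by the Poincar\'e lemma with centre $v_i$. Then $\alpha-\gamma_i=dh_i$, where $h_i$ is locally Lipschitz and $h_i(v_i)=0$. Put
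\[\gamma=\alpha-d\sum_i\chi_ih_i.\]
For any $j$ we have $\gamma=\gamma_j-d\sum_i\chi_i(h_i-h_j)$, and $d(h_i-h_j)=\gamma_j-\gamma_i$. So $\gamma$ is a smooth primitive of $g^*\omega-\omega$.

We apply Moser's method. The forms $\omega_t=\omega+t\,d\gamma$, $0\le t\le1$, are uniformly positive. Let $\psi$ be the time-one map of the vector field $X_t$ defined by $\omega_t(X_t,\cdot)=-\gamma$. Then $g\psi\in G^\infty$.

Let $A$ be admissible, and let $b$ be the supremum of $|f-A|$ on a disc of large fixed radius about $x$. By \eqref{e:model}, near $x$ the form $\alpha$ is $O(b)$, and $\det Dg-1$ is $O(b)$ in every $C^m$. Hence $\gamma$ and $X_t$ are $O(b)$ in every $C^m$ near $x$. Taking $A$ to be a translation shows that $X_t$ is uniformly bounded in every $C^m$. So its flow lines have bounded length, and, after enlarging the disc, $\psi-\id$ is $O(b)$ in every $C^m$ near $x$. Thus $g\psi$ is a model. Its value at $x$ depends only on $f$, $g$ and the partition of unity within a bounded distance of $x$. The construction commutes with rescaling.

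\medskip\noindent\textbf{Step 4: conclusion.}
Fix a $\Z^2$-periodic partition of unity as in Step 3, indexed by $\Z^2$, and let $\chi^k$ be its rescaling by $2^{-k}$. Let $f_{k\ell}$ be the correction of $g_k$ made with $\chi^k$. We pass to $f_{(k+1)\ell}$ in $\ell=2p^2$ moves, where $p$ is a large integer.

In the first $p^2$ moves we keep $\chi^k$, and switch the choices in Step 2 from $g_k$ to $g_{k+1}$ on one coset of $p\Z^2$ at a time. In the other $p^2$ moves we keep $g_{k+1}$, and use the partition formed by the functions $(1-\vartheta)\chi^k_v$ and $\vartheta\chi^{k+1}_w$. Here $\vartheta$ is the sum of the $\chi^k_v$ over an increasing union of cosets of $p\Z^2$. Each move changes the corrected map only within distance $C2^{-k}$ of one rescaled coset, and $C$ does not depend on $p$. Taking first $R$ and then $p$ large gives (ii).
\end{proof}

\subsection{Pieces and convex sets}

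By Proposition \ref{p:models}, $f_n^{-1}f_{n+1}$ is a product of maps $e_a\in G^\infty$ supported in $\frac12B_a$, where the $B_a$ are disjoint discs of radius $Rr_n$. We discard trivial factors, and call the remaining indices $a$ the \emph{pieces} of \emph{level} $n(a)=n$. Let $\cP$ be the set of all pieces. Give it the partial order generated by
\[a\prec b\quad\text{if}\quad n(a)<n(b)\ \text{ and }\ B_a\cap B_b\ne\emptyset.\]
Put $\widehat B_a=\Lambda B_a$, where $\Lambda=(1+2^{-1/\ell})/(1-2^{-1/\ell})$. Then $a\preceq b$ implies $\widehat B_b\subset\widehat B_a$.

A set $\cS\subset\cP$ is \emph{convex} if $a\prec c\prec b$ with $a,b\in\cS$ implies $c\in\cS$. Let $e^n_\cS$ be the product of the $e_a$ with $a\in\cS$ and $n(a)<n$, with levels increasing from left to right.

\begin{lem}\label{l:convex}
Let $\cS$ be convex, let $x\in\R^2$, and put $y=e_\cS^n(x)$. Either $De^n_\cS(x)=I$, or there are $a\preceq b$ in $\cS$ with $y\in B_a$, $x\in B_b$ and
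\begin{equation}\label{e:deriv}
De^n_\cS(x)=Df_{n(a)}(y)^{-1}\,Df_{n(b)+1}(x).
\end{equation}
Consequently $e^n_\cS$ converges uniformly to an $L'$-Lipschitz map $e_\cS\in G$, where $L'$ depends only on $L$.
\end{lem}

\begin{proof}
Apply the factors to $x$ one at a time. Say that a piece $c\in\cS$ is visited if the current point lies in $B_c$ when $e_c$ is applied. If no piece is visited, then $De^n_\cS(x)=I$. Otherwise let $b$ be the first piece visited and $a$ the last. Between two consecutive visits, the point lies in the discs of both pieces. So the visited pieces form a chain. Any piece of intermediate level whose disc contains the current point lies between two members of this chain, and so belongs to $\cS$. Hence $e^n_\cS$ agrees near $x$ with the product of all pieces of levels $n(a),\dots,n(b)$, which is $f_{n(a)}^{-1}f_{n(b)+1}$. This proves \eqref{e:deriv}, and with it a uniform Lipschitz bound. Convergence follows because $\sum r_n<\infty$.
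\end{proof}

In particular $f=f_0e_\cP$. Incomparable pieces have disjoint discs, so they commute. Therefore, if $\cS$ is convex and $\cS_0,\dots,\cS_p$ are the level sets of an order-preserving map $\cS\to\{0,\dots,p\}$, then the $\cS_i$ are convex and
\begin{equation}\label{e:split}
e_\cS=e_{\cS_0}\cdots e_{\cS_p}.
\end{equation}
A \emph{cluster map} in a disc $D$ is a map $e_\cS$, where $\cS$ is convex and $\widehat B_a\subset D$ for all $a\in\cS$.

\begin{lem}\label{l:cover}
Let $\mathcal F_1,\dots,\mathcal F_m$ be families of disjoint discs. Let $\cS$ be convex, and suppose that each $\widehat B_a$, $a\in\cS$, lies in a disc of one of the families. Then $e_\cS=q_1\cdots q_m$, where $q_j$ is a product of cluster maps, one in each disc of $\mathcal F_j$.
\end{lem}

\begin{proof}
Send $a$ to the largest $j$ such that $\widehat B_a$ lies in a disc of $\mathcal F_j$. This map preserves the order, so \eqref{e:split} applies. For $D\in\mathcal F_j$, the set of $a\in\cS_j$ with $\widehat B_a\subset D$ is convex.
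\end{proof}

\subsection{A local version}

The following lemma is needed only to pass from the disc to closed surfaces.

\begin{lem}\label{l:localsmooth}
Let $U$ be a disc, and $f:U\to\R^2$ a bi-Lipschitz embedding which preserves area and orientation. Let $X\subset U$ be compact, and suppose that $f$ is smooth near a relatively closed set $Z\subset U$. Then there is $e\in G(U)$ such that $fe^{-1}$ is smooth near $X\cup Z$.
\end{lem}

\begin{proof}
Choose discs $X\subset U_1\Subset U_2\Subset U$. Each step in the proof of Proposition \ref{p:models} is a local rule of range $O(r_n)$. So for $n\ge n_0$, with $n_0$ large, that proof gives uniformly bi-Lipschitz smooth area-preserving embeddings $f_n:U_2\to\R^2$ converging to $f$. As before, $f_{n+1}=f_n$ outside discs $\frac12B_a$.

We make one change in Step 1: we take $g_v=f$ whenever the domain of $g_v$ lies in a fixed compact neighbourhood of $Z\cap\overline{U_2}$ around which $f$ is smooth. These maps form a bounded class. So \eqref{e:model} still holds with $C_mr$ added to its right side, which is enough for the uniform bounds. By Lemma \ref{l:glue}(b), and since $\gamma=0$ away from the set where $g\neq f$, we get $f_n=f$ on a fixed neighbourhood of $Z$ in $U_2$.

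The maps $e_a$ are defined whenever $B_a\subset U_2$, and the proof of Lemma \ref{l:convex} applies to them. Let $\cS$ be the convex set of pieces of level at least $n_0$ such that $\widehat B_a$ meets $U_1$, and put $e=e_\cS$. For large $n_0$, the map $e$ lies in $G(U_2)$ and is the identity near $Z$. The pieces of level at least $n_0$ move a point by $O(r_{n_0})$ in total. So the points of a fixed neighbourhood of $X$ meet only pieces of $\cS$, and $f=f_{n_0}e$ on that neighbourhood. Hence $fe^{-1}=f_{n_0}$ near $X$.
\end{proof}

\section{Reduction to small distortion}\label{s:reduce}

We now prove that, modulo commutators, every element of $G$ factors into maps of small distortion. It will be essential that the bound does not depend on $\varepsilon$.

\begin{prop}\label{p:reduce}
For all $L,K\ge1$ there is $N=N(L,K)$ with the following property. Let $0<\varepsilon\le1$, and let $f\in G$ be $L$-Lipschitz and supported in $B_1$, with $\|f\|\le K\varepsilon$. Then $f\sim_Nw_1\cdots w_N$, where the $w_i\in G$ are supported in $B_N$ and $\|w_i\|\le\varepsilon$.
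\end{prop}

Fix such an $f$, and its pieces. The main step is the following lemma.

\begin{lem}\label{l:corona}
For every $\delta>0$ there is $n=n(L,K,\delta)$ such that every cluster map $e_\cS$ in a disc $D$ can be written as
\[e_\cS=w_1\cdots w_n\,q_1\cdots q_{m_0}.\]
Here the $w_i$ are supported in $D$ and $\|w_i\|\le\varepsilon$. Each $q_j$ is a product of cluster maps in the discs $D'$ of a sparse family, with $10D'\subset2D$. The total area of these families is at most $\delta|D|$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:reduce}]
We have $f=f_0e_\cP$. By \eqref{e:model}, $f_0$ lies in a bounded class and $\|f_0-\id\|_{C^2}\le CK\varepsilon$. So Lemma \ref{l:smooth}(b) factors $f_0$ as required. The map $F_0=e_\cP$ is a cluster map in $B_{R_0/2}$, for some $R_0=R_0(L)$.

Suppose that $F_j$ is a product of translates of cluster maps, in discs whose doubles are disjoint and lie in $B_{2^{-j}R_0}$. Apply Lemma \ref{l:corona} in all these discs at once. This gives
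\[F_j=w_{j,1}\cdots w_{j,n}\,q_1\cdots q_{m_0},\]
where the $q_i$ are supported in sparse families of total area at most $\delta|B_{2^{-j}R_0}|$. For a small absolute $\delta$, Proposition \ref{p:compress} applies at scale $2^{-j}R_0$, with $\sigma=\frac12$. It replaces $q_1\cdots q_{m_0}$ by a map $F_{j+1}$ of the same form as $F_j$. All cluster maps are $L'$-Lipschitz, so the constants do not depend on $j$. Lemma \ref{l:swindle}, rescaled by $R_0$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:corona}]
Constants $C$ depend only on $L$. For a disc $B$ of radius $r$, put
\[\beta(B)=r^{-1}\min_{A\text{ admissible}}\ \sup_B|f-A|.\]
Using a translation for $A$ gives $\beta(B)\le K\varepsilon$. Allowing all affine maps would change $\beta(B)$ by at most a factor $C$. Indeed, if $|f-A|\le br$ on $B$ with $b$ small, then $|DA|\le L+b$, and Stokes' formula gives $\det DA=1+O(b)$. So $A$ can be normalized at a cost $O(br)$.

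Put $\beta_a=\beta(2\widehat B_a)$, and let $A_a$ be the linear part of a minimizer. By \eqref{e:model},
\begin{equation}\label{e:acc}
|Df_{n(a)}-A_a|+|Df_{n(a)+1}-A_a|\le C\beta_a\quad\text{on }B_a.
\end{equation}
Likewise, after rescaling $B_a$ to $B_2$, the map $e_a$ lies in a bounded class and $\|e_a-\id\|_{C^2}\le C\beta_a\le CK\varepsilon$. By Lemma \ref{l:smooth}(b), $e_a$ is a product of at most $CK$ maps of norm at most $\varepsilon$ supported in $B_a$.

\medskip\noindent\textbf{Step 1: layers.}
Let $\eta=\varepsilon/C''$, where $C'$ and then $C''$ are large constants depending on $L$. Call $a$ \emph{rough} if $\beta_a>\eta$. Call a pair $a\prec b$ a \emph{break} if one of its members is rough, or if $|A_a-A_b|>C'\eta$. The \emph{depth} $d(b)$ of $b\in\cS$ is the largest $p$ for which $\cS$ contains a chain
\begin{equation}\label{e:chain}
a_1\prec b_1\preceq a_2\prec b_2\preceq\dots\preceq a_p\prec b_p\preceq b
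\end{equation}
in which every $(a_i,b_i)$ is a break. Depth preserves the order, and it increases strictly across a break.

So the layer $\cS_i=\{d=i\}$ contains no break. Its rough pieces are therefore incomparable with all its other pieces, and their product is a product of at most $CK$ maps of norm at most $\varepsilon$. The remaining pieces of $\cS_i$ form a convex set. By \eqref{e:deriv} and \eqref{e:acc}, their product has norm at most $C(1+C')\eta\le\varepsilon$. By \eqref{e:split}, for any $P\ge1$,
\[e_\cS=w_1\cdots w_n\,e_{\cS'},\qquad \cS'=\{d\ge P\},\quad n\le CKP,\]
with $w_i$ as in the statement.

\medskip\noindent\textbf{Step 2: deep pieces cover little area.}
Let $N_1,N_2$ be the functions of Lemma \ref{l:QD} for the disc $D$, the $1$-Lipschitz map $F=(f-\id)/(K\varepsilon)$, and $t=\eta/(CK\varepsilon)$ with $C$ large. Note that $t$ depends only on $L$ and $K$. We claim that
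\begin{equation}\label{e:depth}
d(b)\le2\ell N_1(x)+N_2(x)\quad\text{for }x\in\widehat B_b.
\end{equation}
Consider a chain \eqref{e:chain}. For each piece $a$ in it we have $x\in\widehat B_a$. Write $s$ for the radius of $\widehat B_a$.

If $a$ is rough and $3s\le2^{-k}<6s$, then $B(x,2^{-k})\supset2\widehat B_a$, so $\beta(B(x,2^{-k}))>\eta/3$. Thus $k$ is counted by $N_1(x)$. Each $k$ arises from at most $\ell$ levels, and each level occurs in at most two breaks of the chain. So at most $2\ell N_1(x)$ breaks have a rough member.

If $a$ is not rough, take the dyadic square containing $x$ with side in $(s/4,s/2]$. It lies in $2\widehat B_a$. By the divergence theorem, the mean of $Df$ over it is within $C\eta$ of $A_a$. For large $C'$, each of the remaining breaks therefore gives a jump larger than $\eta$ in these means. There are at most $N_2(x)$ of them, and \eqref{e:depth} follows.

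By Lemma \ref{l:QD}, the set $E=\bigcup_{b\in\cS'}\widehat B_b$ has area at most $C(L,K)|D|/P$.

\medskip\noindent\textbf{Step 3: regrouping the deep pieces.}
Let $\Omega=\bigcup_{b\in\cS'}1000\widehat B_b$. By the maximal inequality $|\Omega|\le C|E|$. If the centre of $\widehat B_b$ lies in $\frac12D'$, where $D'$ is a Whitney disc of $\Omega$, then the radius of $D'$ is at least nine times that of $\widehat B_b$. So $\widehat B_b\subset D'$. Keep only the Whitney discs which contain some $\widehat B_b$, and apply Lemma \ref{l:cover} to $\cS'$. For large $P$ these discs have total area at most $\delta|D|$. They meet $D$ and are small compared with it, so $10D'\subset2D$.
\end{proof}

\section{Maps of small distortion are products of commutators}\label{s:small}

The goal of this section is Theorem \ref{t:local}. We state two lemmas, deduce the theorem from them, and then prove them. Constants denoted $C$ or $C_i$ are now absolute.

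\begin{lem}[Averaging]\label{l:avg}
There is $C_1\ge1$ such that, for each $\theta>0$, there are $\varepsilon_0>0$, $N$ and a bounded class in $G^\infty$ with the following property. If $f\in G$ is supported in $B_1$ and $\|f\|\le\varepsilon\le\varepsilon_0$, then $f\sim_Nsf'$, where $s$ is in the class, $f'$ is supported in $B_5$, and
\[\|f'\|\le C_1\varepsilon,\qquad\|Df'-I\|_{L^2}\le\theta\varepsilon.\]
\end{lem}

\begin{lem}[Concentration]\label{l:conc}
There are $C_2\ge1$ and $\kappa_0>0$ such that, for each $0<\sigma\le1$, there are $\theta>0$, $N$ and a bounded class in $G^\infty$ with the following property. If $f\in G$ is supported in $B_5$, $\|f\|\le\kappa\le\kappa_0$ and $\|Df-I\|_{L^2}\le\theta\kappa$, then $f\sim_Nsf'$, where $s$ is in the class, $f'$ is supported in $B_\sigma$, and $\|f'\|\le C_2\kappa$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:local}]
\textbf{Step 1: maps of small norm.}
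We choose constants in the following order. Let $N_0=N(2,C_1C_2)$ be given by Proposition \ref{p:reduce}. Let $\sigma$ be small in terms of $N_0$. Let $\theta$ be given by Lemma \ref{l:conc}, and $\varepsilon_0$ by Lemma \ref{l:avg}. Finally, fix $\varepsilon\le\varepsilon_0$ with $C_1\varepsilon\le\kappa_0$ and $C_1C_2\varepsilon\le1$.

Let $F\in G$ be supported in $B_1$, with $\|F\|\le\varepsilon$ and $\Cal(F)=0$. The two lemmas give $F\sim sh$, where $s$ lies in a bounded class, $h$ is supported in $B_\sigma$, and $\|h\|\le C_1C_2\varepsilon$. By Proposition \ref{p:reduce} at scale $\sigma$, the map $h$ is equivalent to a product of $N_0$ maps of norm at most $\varepsilon$ supported in $B_{N_0\sigma}$. As $\sigma$ is small, we can translate them into disjoint discs in $B_{1/4}$. The product $w$ of the translates satisfies $\|w\|\le\varepsilon$ and, by \eqref{e:cal},
\[|\Cal(w)|\le CN_0(N_0\sigma)^4\varepsilon.\]
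So, as $\sigma$ is small, the map $\tau=\tau_{1/4}^t$ with $\Cal(\tau)=-\Cal(w)$ has $\|\tau\|\le\varepsilon$. Its support is disjoint from that of $w$. Thus $F'=\tau w$ is supported in $B_{1/2}$, with $\|F'\|\le\varepsilon$ and $\Cal(F')=0$.

We have $F\sim s\tau^{-1}F'$. The map $s\tau^{-1}$ lies in a bounded class and has zero Calabi invariant, so $F\sim F'$ by Lemma \ref{l:smooth}(a). Rescale and repeat. Lemma \ref{l:swindle}, with $n=0$, gives $F\sim\id$ with an absolute constant.

\medskip\noindent\textbf{Step 2: the general case.}
Let $f$ be as in the theorem, and let $\varepsilon'=\varepsilon/C$ with $C$ large. Proposition \ref{p:reduce}, with $K=(L+1)/\varepsilon'$, gives $f\sim w_1\cdots w_N$, where $\|w_i\|\le\varepsilon'$ and $w_i$ is supported in $B_N$. By \eqref{e:cal} there are $t_i$ such that $w_i\tau_N^{t_i}$ has norm at most $\varepsilon$ and zero Calabi invariant. By Step 1, rescaled, $w_i\sim\tau_N^{-t_i}$. Since $\Cal(f)=0$ we have $\sum t_i=0$, and so $f\sim\id$.
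\end{proof}

\subsection{Averaging}

To average a map we must first split it into many small factors. The maps $\Phi_{tu}$ do not serve this purpose: their derivatives involve $D^2u$ at points which depend on $t$, and $D^2u$ is merely bounded. We use instead the following substitute for the flow of a Lipschitz vector field.

\begin{lem}\label{l:root}
Let $0<\kappa\le\eta$ be sufficiently small. Let $W$ be a Lipschitz vector field vanishing outside $B_2$, with $|DW|\le\kappa$ and $|\dv W|\le\eta\kappa$. Then there is $g\in G$, supported in $B_4$, with
\[\|g\|\le C\kappa,\qquad\|Dg-I-DW\|_{L^2}\le C\eta\kappa.\]
\end{lem}

\begin{proof}
Let $C_0$ be three times the constant of Lemma \ref{l:CZ}. Let $\mathcal V$ be the set of $v\in C^{1,1}$ which vanish outside $B_4$ and satisfy $|D^2v|\le C_0\kappa$. It is convex, and compact in the $C^1$ topology. For $v\in\mathcal V$, the field $W_v=W\circ p_v^-$ vanishes outside $B_3$, and satisfies $|DW_v|\le2\kappa$ and $|\dv W_v|\le C\eta\kappa$. We claim that, for a suitable $C_3$, the convex set
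\[\Gamma(v)=\{v'\in\mathcal V:\ \|JD^2v'-DW_v\|_{L^2}\le C_3\eta\kappa\}\]
is not empty.

By Bogovskii's theorem \cite{Bo}, there is a field $V\in W_0^{1,2}(B_3)$ with $\dv V=\dv W_v$ and $\|DV\|_{L^2}\le C\|\dv W_v\|_{L^2}\le C\eta\kappa$. Then $W_v-V=J\nabla u$, where $u\in W^{2,2}$ vanishes outside $B_3$. Apply Lemma \ref{l:CZ} to $u$ with $\lambda=3\kappa$. The set $\Omega$ is contained in $\{\mathcal M|DV|>\kappa\}$, so $|\Omega|\le C\eta^2$. Hence $u_\lambda\in\mathcal V$, and
\[\|JD^2u_\lambda-DW_v\|_{L^2}\le\|DV\|_{L^2}+(C_0+2)\kappa|\Omega|^{1/2}\le C_3\eta\kappa.\]
This proves the claim.

If $v_n\to v$ and $v_n'\to v'$ in $\mathcal V$, then $J\nabla v_n'-W_{v_n}\to J\nabla v'-W_v$ uniformly. By lower semicontinuity of the Dirichlet integral, $\Gamma$ has closed graph. The Kakutani--Fan--Glicksberg theorem \cite{Gl} says that a correspondence of a compact convex set to itself, with closed graph and non-empty convex values, has a fixed point. So there is $v\in\Gamma(v)$. Put $g=\Phi_v$. By \eqref{e:gen},
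\[(Dg-I-DW)\circ p_v^-=JD^2v-DW_v+O(\kappa^2),\]
and the left side vanishes outside $B_4$.
\end{proof}

Fix a smooth radial probability density $\zeta$ compactly supported in $B_1$, and put $\zeta_r=r^{-2}\zeta(\cdot/r)$.

\begin{proof}[Proof of Lemma \ref{l:avg}]
Let $M\ge2$ be a large integer. The constants below do not depend on $M$.

\medskip\noindent\textbf{Step 1: removing the smooth part.}
Write $f=\Phi_u$ and put $s=\Phi_{u*\zeta_{1/M}}$. This map lies in a bounded class depending only on $M$, and $|f-s|\le C\varepsilon/M$. So $h=s^{-1}f=\id+w$ is supported in $B_{3/2}$, and
\[|w|\le C\varepsilon/M,\qquad|Dw|\le C\varepsilon,\qquad|\dv w|=|\det Dw|\le C\varepsilon^2.\]

\medskip\noindent\textbf{Step 2: approximate roots.}
We construct $g_1,\dots,g_M$ supported in $B_4$, with $\|g_i\|\le C\varepsilon/M$. Put $h_0=\id$ and $h_i=g_i\cdots g_1$. Suppose that $h_{i-1}$ has been constructed. Then $\|h_{i-1}\|\le C\varepsilon$, so for small $\varepsilon$ the map $h_{i-1}$ is $2$-Lipschitz and sends $B_{3/2}$ into $B_2$. Lemma \ref{l:root} applies to $W=M^{-1}w\circ h_{i-1}^{-1}$, with $\kappa=C\varepsilon/M$ and $\eta=C\varepsilon$. The value of $\kappa$ uses only the Lipschitz bound $2$, so the constants do not grow with $i$. Let $g_i$ be the resulting map. Then
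\[Dh_i-Dh_{i-1}=\bigl((Dg_i-I)\circ h_{i-1}\bigr)Dh_{i-1}\]
differs from $M^{-1}Dw$ by $O(\varepsilon^2/M)$ in $L^2$. Summing over $i$, we find that $e=hh_M^{-1}$ satisfies
\[\|e\|\le C\varepsilon,\qquad\|De-I\|_{L^2}\le C\varepsilon^2.\]
Poincar\'e's inequality, applied to $g_i-\id-W$, also gives
\begin{equation}\label{e:L1}
\|g_i-\id\|_{L^1}\le C\frac\varepsilon M\Bigl(\frac1M+\varepsilon\Bigr).
\end{equation}

\medskip\noindent\textbf{Step 3: random translations.}
Let $t_1,\dots,t_M$ be independent random vectors with density $\zeta$. Let $g_i'$ be the translate of $g_i$ by $t_i$, and put $k_0=\id$ and $k_i=g_i'\cdots g_1'$. Then $k_M\sim h_M$, the map $k_M$ is supported in $B_5$, and $\|k_M\|\le C\varepsilon$. Put
\[\xi_i(x)=(Dg_i-I)\bigl(k_{i-1}(x)-t_i\bigr).\]
Then $|\xi_i|\le C\varepsilon/M$, and the chain rule gives $Dk_M=I+\sum\xi_i+O(\varepsilon^2)$ almost everywhere.

The conditional expectation of $\xi_i(x)$, given $t_1,\dots,t_{i-1}$, is the value of $(Dg_i-I)*\zeta$ at $k_{i-1}(x)$. Integrating by parts bounds it by a constant times \eqref{e:L1}. After these expectations are subtracted, the $\xi_i(x)$ are martingale differences, and so are orthogonal. Hence
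\[\mathbb E\,\|Dk_M-I\|_{L^2}^2\le C\varepsilon^2(M^{-1}+\varepsilon^2).\]
Fix $t_1,\dots,t_M$ for which this bound holds without the expectation, and put $f'=ek_M$. Then $f=seh_M\sim sf'$, $\|f'\|\le C_1\varepsilon$, and $\|Df'-I\|_{L^2}\le C\varepsilon(M^{-1/2}+\varepsilon)$. Take $M$ large and $\varepsilon_0$ small in terms of $\theta$.
\end{proof}

\subsection{Concentration}

\begin{proof}[Proof of Lemma \ref{l:conc}]
Write $f=\Phi_u$. By \eqref{e:gen}, $|D^2u|\le2\kappa$ and $\|D^2u\|_{L^2}\le C\theta\kappa$. Apply Lemma \ref{l:CZ} with $\lambda=\sqrt\theta\,\kappa$, so that $|\Omega|\le C\theta$.

Starting from $u_\lambda$, add the functions $b_i$ one Whitney subfamily at a time. Every partial sum has second derivative at most $C\kappa$. By \eqref{e:loc},
\[f=\Phi_{u_\lambda}q_1\cdots q_{m_0},\qquad\|q_j\|\le C\kappa,\]
where $q_j$ is supported in the sets $p(D_i)$. Here $D_i=B(x_i,r_i)$ runs through the $j$-th subfamily, and $p$ changes distances by a factor in $[\frac12,\frac32]$. These sets lie in the discs $B(p(x_i),\frac32r_i)$, which form a sparse family because the discs $30D_i$ are disjoint. Their total area is at most $C\theta$. For small $\theta$, Proposition \ref{p:compress} gives $q_1\cdots q_{m_0}\sim q$, with $q$ supported in $B_\sigma$ and $\|q\|\le C\kappa$.

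Next put $u'=u_\lambda*\zeta_\sigma$ and $s=\Phi_{u'}$. The map $s$ lies in a bounded class depending only on $\sigma$. The function $v=u_\lambda-u'$ satisfies $|D^kv|\le C\lambda\sigma^{2-k}$ for $k=0,1,2$. Cut it into $n\le C\sigma^{-2}$ terms with a partition of unity subordinate to discs of radius $\sigma/2$ with bounded overlap. Add these terms to $u'$ one at a time. Every partial sum has second derivative at most $C\lambda$, so \eqref{e:loc} gives
\[\Phi_{u_\lambda}=s\,y_1\cdots y_n,\qquad\|y_i\|\le C\lambda,\]
with each $y_i$ supported in a disc of radius $3\sigma/4$. Translate all the $y_i$ into $B_\sigma$. The product $y$ of the translates has norm at most $(1+C\lambda)^n-1$, which is at most $\kappa$ when $\theta$ is small in terms of $\sigma$. Take $f'=yq$.
\end{proof}

\section{Simplicity}\label{s:simple}

We now prove Theorem \ref{t:simple}. Let $\Gamma$ be either of the groups in its statement, and $\Gamma^\infty$ its subgroup of smooth elements. Mass flow is dual to flux on diffeomorphisms, and it vanishes on maps supported in a disc \cite{Fa}. So $\Gamma^\infty$ is the Hamiltonian group if $\Sigma$ is closed, and the smooth kernel of $\Cal$ if $\Sigma=\D$. In both cases it is simple \cite{Ba}.

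For $\alpha>0$, let $\mathcal N_\alpha\subset\Gamma$ be the subgroup generated by the commutators $[g,h]$, where $g$ and $h$ are bi-Lipschitz area-preserving maps supported in one smooth closed disc of area at most $\alpha$. It is normalized by all area-preserving diffeomorphisms.

\begin{lem}\label{l:gen}
For every $\alpha>0$ we have $\Gamma=\Gamma^\infty\mathcal N_\alpha$.
\end{lem}

\begin{proof}
It is enough to write each $f\in\Gamma$ as a product of smooth area-preserving maps and elements of $\mathcal N_\alpha$. The smooth factors can then be collected into one, which lies in $\Gamma$ because $\mathcal N_\alpha\subset\Gamma$.

First let $f\in G(U)$, where $U$ is $\D$ or a round disc in a Darboux chart. Write $f=f_ne_\cS$, where $\cS$ is the set of pieces of level at least $n$. For large $n$, the smooth map $f_n$ lies in $G(U)$. Apply Lemma \ref{l:cover} to the discs of radius $3\Lambda Rr_n$ centred on a square lattice of mesh $\Lambda Rr_n$. This writes $e_\cS$ as a finite product of $L'$-Lipschitz maps. Each is supported in a disc of radius $O(r_n)$, within distance $O(r_n)$ of the support of $f$. By \eqref{e:cal}, the Calabi invariant of each factor can be cancelled by a uniformly Lipschitz smooth map supported in the doubled disc. Theorem \ref{t:local} then writes it as a product of commutators supported in a disc of radius $O(r_n)$. For large $n$ this disc lies in $U$ and has area less than $\alpha$.

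Now let $\Sigma$ be closed. Cover it by compact sets $X_1,\dots,X_k$, where $X_i$ lies in a round disc $U_i$ which is relatively compact in a Darboux chart. The image of $\overline{U_i}$ under any homeomorphism lies in a smooth disc, and hence in a Darboux chart. By Lemma \ref{l:localsmooth} we can choose $e_i\in G(U_i)$ successively so that $fe_1^{-1}\cdots e_i^{-1}$ is smooth near $X_1\cup\dots\cup X_i$. For $i=k$ this map is a diffeomorphism, and the previous paragraph applies to each $e_i$.
\end{proof}

What remains is the classical commutator argument; compare \cite{Ep}.

\begin{proof}[Proof of Theorem \ref{t:simple}]
Let $H\subset\Gamma$ be a normal subgroup containing some $h\ne\id$. Choose a small closed disc $D$ with $h(D)\cap D=\emptyset$, and a smaller disc $D'$ in its interior. Suppose that $g_1,g_2\in\Gamma$ are supported in $D$. Then $hg_1^{-1}h^{-1}$ commutes with both, so
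\[[g_1,g_2]=[\,g_1hg_1^{-1}h^{-1},\,g_2\,]\in H.\]
Hence $H$ contains the commutator of any two bi-Lipschitz area-preserving maps supported in $D'$. When $\Sigma=\D$, we first cancel their Calabi invariants by maps with disjoint supports in $D\setminus D'$, which does not change the commutator.

In particular $H\cap\Gamma^\infty$ is non-trivial, and so $H\supset\Gamma^\infty$. Let $\alpha$ be less than the area of $D'$. Any smooth closed disc of area at most $\alpha$ can be moved into $D'$ by an element of $\Gamma^\infty$. Hence $H\supset\mathcal N_\alpha$, and $H=\Gamma$ by Lemma \ref{l:gen}.

On the disc, the kernel of $\Cal$ is simple and non-abelian, hence perfect. It is therefore the commutator subgroup of $\HL(\D,\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cal}]
Choose a smooth $s$ with $\Cal(s)=\Cal(f)$. By Theorem \ref{t:simple}, $fs^{-1}$ is a product of commutators. So every extension takes the value $\Cal(s)=\Cal(f)$ at $f$, and $f$ is a product of commutators if $\Cal(f)=0$. Conversely, an extension exists by \cite{CGHMSS2}, and it vanishes on products of commutators.
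\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AF} K. Abe and K. Fukui, On the structure of the group of Lipschitz homeomorphisms and its subgroups, \emph{J. Math. Soc. Japan} 53 (2001).
\bibitem{An} R. D. Anderson, The algebraic simplicity of certain groups of homeomorphisms, \emph{Amer. J. Math.} 80 (1958).
\bibitem{Au} P. Auscher, On $L^p$ estimates for square roots of second order elliptic operators on $\R^n$, \emph{Publ. Mat.} 48 (2004).
\bibitem{Ba} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978).
\bibitem{BZ} B. Bauwens and M. Zimand, Online matching games in bipartite expanders and applications, preprint.
\bibitem{Bo} M. E. Bogovskii, Solution of the first boundary value problem for the equation of continuity of an incompressible medium, \emph{Soviet Math. Dokl.} 20 (1979).
\bibitem{CGHMSS1} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, Quantitative Heegaard Floer cohomology and the Calabi invariant, \emph{Forum Math. Pi} 10 (2022).
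\bibitem{CGHMSS2} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces, arXiv:2206.10749.
\bibitem{CGHS} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini, Proof of the simplicity conjecture, \emph{Ann. of Math.} 199 (2024).
\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.
\bibitem{DRS} G. C. David, M. Romney and R. Schul, Factorization and piecewise affine approximation of bi-Lipschitz mappings on large sets, arXiv:2409.05825.
\bibitem{Do} J. R. Dorronsoro, A characterization of potential spaces, \emph{Proc. Amer. Math. Soc.} 95 (1985).
\bibitem{Ed} O. Edtmair, Smooth perfectness of Hamiltonian diffeomorphism groups, arXiv:2509.16327.
\bibitem{EK} R. D. Edwards and R. C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} 93 (1971).
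\bibitem{Ep} D. B. A. Epstein, The simplicity of certain groups of homeomorphisms, \emph{Compositio Math.} 22 (1970).
\bibitem{Fa} A. Fathi, Structure of the group of homeomorphisms preserving a good measure on a compact manifold, \emph{Ann. Sci. \'Ecole Norm. Sup.} 13 (1980).
\bibitem{FFP} P. Feldman, J. Friedman and N. Pippenger, Wide-sense nonblocking networks, \emph{SIAM J. Discrete Math.} 1 (1988).
\bibitem{Gi} J. Giblin, Simplicity of $QC(S^n)$ and $LIP(S^n)$, arXiv:math/0506599.
\bibitem{Gl} I. L. Glicksberg, A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points, \emph{Proc. Amer. Math. Soc.} 3 (1952).
\bibitem{GMP} \L. Grabowski, A. M\'ath\'e and O. Pikhurko, Measurable equidecompositions for group actions with an expansion property, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Ha} P. Ha\"issinsky, L'invariant de Calabi pour les hom\'eomorphismes quasiconformes du disque, \emph{C. R. Math. Acad. Sci. Paris} 334 (2002).
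\bibitem{Hu} V. Humili\`ere, The Calabi invariant for some groups of homeomorphisms, arXiv:0811.3133.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Hecke operators and distributing points on the sphere I, II, \emph{Comm. Pure Appl. Math.} 39 (1986) and 40 (1987).
\bibitem{Ma} J. N. Mather, The vanishing of the homology of certain groups of homeomorphisms, \emph{Topology} 10 (1971).
\bibitem{Mu} J. Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, \emph{Ann. of Math.} 72 (1960).
\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, Quasiconformal extension from dimension $n$ to $n+1$, \emph{Ann. of Math.} 115 (1982).
\bibitem{Vi} G. X. Viennot, Heaps of pieces I, in \emph{Combinatoire \'enum\'erative}, Lecture Notes in Math. 1234, Springer, 1986.
\end{thebibliography}

\end{document}
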